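\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lip}{lip}
\newcommand{\ph}{\varphi}
\newcommand{\loc}{\mathrm{loc}}

\title{Canonical smoothing of K\"ahler limit spaces via Ricci flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
  We prove that, in every dimension, a K\"ahler--Ricci flow with Ricci
  curvature bounded from below is determined by the metric space it
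  comes out of. This space may be singular, and the complex structure
  is not part of the data. On compact manifolds no upper bound on the
  curvature is needed. It follows that non-collapsed limits of K\"ahler
  manifolds with bisectional curvature bounded from below have a
  canonical smoothing, which is continuous for the Gromov--Hausdorff
  topology.
\end{abstract}

\section*{Introduction}
Many singular metric spaces can be smoothed by the Ricci flow. One
approximates the space by manifolds with a lower curvature bound, flows
the approximations and extracts a limit; see the survey \cite{Sim24}.
The result is an invariant of the space only if it does not depend on
the approximations. This leads to a uniqueness problem in which the
initial datum is nothing more than a distance. We write $d_t$ for the
distance of $g(t)$, and all manifolds are connected.

\begin{dfn}\label{mic}
  A complete Ricci flow $(M,g(t))_{t\in(0,T]}$ has $(X,d)$ as metric
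  initial condition if $d_t$ converges locally uniformly, as $t\to0$,
  to a distance $d_0$ on $M$ such that $(M,d_0)$ is isometric to
  $(X,d)$ and $d_0\leq C(1+d_T)$ for some constant $C$.
\end{dfn}
\begin{rem}
  On a compact manifold the last inequality is automatic, and we
  recover the definition of \cite{Ric18}. Every complete flow with
  $\Ric\geq-K$ and $|\Rm|\leq\alpha/t$ has a metric initial condition
  (Theorem \ref{thmdist}).
\end{rem}

Richard \cite{Ric18} showed that a Ricci flow on a compact surface with
curvature bounded from below is determined by its metric initial
condition. In higher dimensions the corresponding question, with only a
lower bound on the Ricci curvature, is the global form of Problem 1.1
of Deruelle, Schulze and Simon \cite{DSS25}, who also assume
$|\Rm|\leq\alpha/t$. We answer it for K\"ahler--Ricci flows, that is,
for Ricci flows which are K\"ahler for a fixed complex structure.

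\begin{thm}\label{uniqthm}
  Let $(M_a,J_a,g_a(t))_{t\in(0,T]}$, $a=1,2$, be complete
  K\"ahler--Ricci flows with the same metric initial condition, and let
  $d_{a,0}$ be their initial distances. Suppose that, for some $K\geq0$,
  \[\Ric_{g_a(t)}\geq-Kg_a(t)\quad\text{on }M_a\times(0,T],\quad a=1,2.\]
  Then every isometry $\ph:(M_1,d_{1,0})\to(M_2,d_{2,0})$ is a smooth
  diffeomorphism, and $\ph^*g_2(t)=g_1(t)$ for all $t\in(0,T]$.
\end{thm}
In particular every isometry of the initial space is an isometry of the
flow. Some curvature assumption is necessary: Topping and Yin
\cite{TY21} found a non-static complete flow whose distances converge
to that of the Euclidean plane. We stress that both flows are assumed
to be K\"ahler; the problem for general Riemannian flows is not settled
here.

The plan of the proof is that of \cite{Ric18}. The curvature bound
makes the metric almost monotone in time, so it has an $L^1$ limit as
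$t\to0$. One shows that the distance determines this limit together
with the underlying conformal structure, and one is left with a scalar
equation. On surfaces, the second step is a theorem of Huber: isometries
of singular surfaces are conformal.

This step has to change in higher dimensions, because $\ph$ may be
neither holomorphic nor antiholomorphic. This already happens for
products, flat tori and K3 surfaces. We show instead that $\ph^*J_2$,
which at first is only a measurable tensor, is smooth and parallel for
every $g_1(t)$. It is parallel in a weak sense on the initial space, and
we encode it in three tensors which solve the Cauchy--Riemann equations
of $J_1$ almost everywhere. The Ricci bound forces the set where the
initial metric blows up to have zero capacity, so these tensors are
holomorphic on all of $M_1$. A maximum principle then shows that they
remain parallel for $t>0$.

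For compact manifolds, Gromov--Hausdorff convergence is enough.
\begin{prop}\label{propGH}
  Let $(M_a,J_a,g_a(t))_{t\in(0,T]}$, $a=1,2$, be K\"ahler--Ricci flows
  on compact manifolds with $\Ric\geq-K$. If both converge, as $t\to0$,
  to the same compact metric space in the Gromov--Hausdorff sense, then
  there is a diffeomorphism $\ph:M_1\to M_2$ with $\ph^*g_2(t)=g_1(t)$
  for all $t$.
\end{prop}
\begin{proof}
  The diameters stay bounded as $t\to0$. By Proposition \ref{propdiam}
  each flow has a metric initial condition, which must be isometric to
  its Gromov--Hausdorff limit. Theorem \ref{uniqthm} applies.
\end{proof}

Together with the existence theory, this gives the canonical smoothing
of the title.
\begin{cor}\label{corcont}
  Let $(M_i,J_i,g_i,p_i)$ be complete K\"ahler manifolds of the same
  dimension, each with bounded curvature, whose holomorphic bisectional
  curvatures are at least $-1$ and whose unit balls have volume at
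  least $v_0>0$. Suppose that they converge to $(X,d,p)$ in the pointed
  Gromov--Hausdorff sense. Then their Ricci flows exist on a common
  interval $[0,T]$, and on $(0,T]$ the whole sequence converges smoothly
  as pointed Riemannian flows. The limit is, up to isometry, the only
  complete K\"ahler--Ricci flow on $(0,T]$ with Ricci curvature bounded
  from below and metric initial condition $(X,d)$.
\end{cor}
\begin{proof}
  By Theorem \ref{thmexist} and Hamilton's compactness theorem, every
  subsequence has a further subsequence converging to a complete
  pointed flow with $\Ric\geq-C$ and $|\Rm|\leq C/t$. The $J_i$ are
  parallel and orthogonal, so they subconverge too, and the limit is a
  K\"ahler--Ricci flow. Theorem \ref{thmdist}, applied to the flows of
  the sequence and to the limit, shows that its pointed metric initial
  condition is $(X,d,p)$. By Theorem \ref{uniqthm}, any two such limits
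  are isometric as pointed flows.
\end{proof}

The closest earlier result is due to Flower, Lee and Schulze
\cite{FLS26}. They obtain the conclusion of Theorem \ref{uniqthm} for
complete Riemannian flows with nonnegative sectional curvature and
$|\Rm|\leq\alpha/t$. They also treat compact flows with a lower bound on
the complex sectional curvature whose initial metric is smooth outside
a closed null set. Flower \cite{Flo26} deals with Reifenberg spaces
under a lower sectional curvature bound. The stability estimate of
\cite{DSS25} uses a Ricci bound, but requires a Reifenberg initial
space with bi-Lipschitz charts. None of these covers the flows of
Corollary \ref{corcont}. For recent progress on surfaces see
\cite{FR26}. On a \emph{fixed} compact complex manifold, flows starting
from a given positive current are studied in \cite{GZ17,DL17}, where
uniqueness is proved, and their initial distances are studied in
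\cite{DGGZ25}. Our task is the converse one of recovering such complex
data from the distance.

Section \ref{sec:exist} recalls the existence theory and shows that a
diameter bound produces a metric initial condition. Section
\ref{sec:complex} compares the two complex structures, and Section
\ref{sec:end} treats the remaining scalar equation. The results we
quote from metric geometry and pluripotential theory are stated in the
appendix.

\section{Existence}\label{sec:exist}

Let $n$ be the complex dimension. We denote by $\omega(t)$, $dV_t$,
$\Delta_t$ and $|\cdot|_t$ the K\"ahler form, volume measure, Laplacian
and norm of $g(t)$. We set $dd^c=2i\partial\bar\partial$, so that
$\tr_{\omega(t)}dd^cf=\Delta_tf$. In a holomorphic chart with Lebesgue
measure $dx$, the equation $\partial_tg=-2\Ric$ reads
\begin{equation}\label{eq:krf}
  \partial_t\omega=-2\Ric(\omega)=dd^c\log\frac{dV_t}{dx},
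\end{equation}
where $\Ric(\omega)$ is the Ricci form. If $\Ric\geq-K$, the scalar
curvature is at least $-2nK$, and
\begin{equation}\label{eq:mono}
  e^{-2Kt}g(t),\quad e^{-Kt}d_t\quad\text{and}\quad e^{-2nKt}dV_t
  \quad\text{increase as $t$ decreases.}
\end{equation}
Constants denoted by $C$ never depend on $t$.

The flows of Corollary \ref{corcont} come from the following theorem of
Bamler, Cabezas-Rivas and Wilking \cite{BCW19}; see also \cite{LT21}.
\begin{thm}\label{thmexist}
  Given $n$ and $v_0>0$, there are $T,C>0$ with the following property.
  Let $(M,J,g)$ be a complete K\"ahler manifold of bounded curvature,
  with bisectional curvature at least $-1$ and unit balls of volume at
  least $v_0$. Then its K\"ahler--Ricci flow exists on $[0,T]$,
  satisfies $\Ric\geq-C$ and $|\Rm|\leq C/t$, and has unit balls of
  volume at least $1/C$.
\end{thm}

On compact manifolds the bound $C/t$ is not needed to obtain an initial
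distance. The tools in the next proof are standard in the study of
diameters of K\"ahler metrics \cite{GGZ23}, and its last step is an
argument of Y.~Li \cite{Li21}.
\begin{prop}\label{propdiam}
  Let $(M,J,g(t))_{t\in(0,T]}$ be a K\"ahler--Ricci flow on a compact
  manifold with $\Ric\geq-K$ and $\sup_t\diam(M,g(t))<\infty$. Then it
  has a metric initial condition.
\end{prop}
\begin{proof}
  Put $\theta=\omega(T)$, $dV_t=e^{-\psi_t}dV_T$ and
  $\tilde\omega(t)=\omega(t)+2t\Ric(\theta)$. Since
  $\theta\leq C\omega(t)$, there is $t_0>0$ such that
  $\frac12\omega(t)\leq\tilde\omega(t)\leq2\omega(t)$ for $t\leq t_0$.
  We only consider such $t$. By \eqref{eq:krf},
  $\tilde\omega(t)=\tilde\omega(t_0)+dd^cu_t$ for smooth functions
  $u_t$, which we normalize by $\max u_t=0$. Their Laplacians
  $\Delta_tu_t=\tr_{\omega(t)}(\tilde\omega(t)-\tilde\omega(t_0))$ are
  uniformly bounded. The Ricci and diameter bounds therefore give
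  $|u_t|\leq C$ (Theorem \ref{thmosc}).

  We have $2\Ric(\theta)+dd^c\psi_t=2\Ric(\omega(t))\geq
  -4K\tilde\omega(t)$, and so
  \[dd^c(\psi_t+4Ku_t)\geq-C\theta.\]
  The volumes are bounded by the Bishop--Gromov inequality. Hence, by
  \eqref{eq:mono}, $\psi_t$ converges in $L^1$ to a function $\psi_0$
  with $e^{-\psi_0}\in L^1$, and $e^{-\psi_t}\leq Ce^{-\psi_0}$. Along
  a sequence $t\to0$, the $\tilde\omega(t_0)$-plurisubharmonic functions
  $u_t$ converge in $L^1$ to a bounded function $u_0$. Thus
  $\psi_0+4Ku_0$ agrees almost everywhere with a
  quasi-plurisubharmonic function. Theorem \ref{thmpsh}(1) gives
  $e^{-\psi_0}\in L^q$ for some $q>1$. By Theorem \ref{thmpsh}(2), the
  $u_t$ are bounded in $C^\gamma$ for some $\gamma\in(0,1)$.

  Integrating $dd^cu_t\wedge\theta^{n-1}$ by parts against a cutoff
  function, we get on every small $\theta$-ball $B_r$
  \[\int_{B_r}\tr_\theta\omega(t)\,dV_T\leq Cr^{2n-2+\gamma}.\]
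  The function $f=d_t(x,\cdot)$ satisfies
  $|df|_T^2\leq\tr_\theta\omega(t)$, so Morrey's lemma yields
  $d_t\leq Cd_T^{\gamma/2}$. The $d_t$ are thus equicontinuous. By
  \eqref{eq:mono} they converge, uniformly, to a distance
  $d_0\geq e^{-KT}d_T$.
\end{proof}

\section{Comparison of the complex structures}\label{sec:complex}

This section contains the main step of the proof.
\begin{prop}\label{uniqcomplex}
  Under the assumptions of Theorem \ref{uniqthm}, $\ph$ is a smooth
  diffeomorphism, and $g_1(t)$ is K\"ahler for $\ph^*J_2$ at every
  time. Moreover $g_1(t)$ and $\ph^*g_2(t)$ have the same limit, almost
  everywhere and in $L^1_\loc$, as $t\to0$.
\end{prop}

In Lemmas \ref{lemL1} to \ref{lemtensor}, $(M,J,g(t))$ is either of the
two flows, $p\in M$ is a base point, and we identify $X$ with
$(M,d_0)$. Since $d_0$ is continuous and $d_0\geq e^{-KT}d_T$, the space
$X$ is proper and has the topology of $M$.

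\begin{lem}\label{lemL1}
  As $t\to0$, $g(t)$ converges almost everywhere and in $L^1_\loc$ to a
  measurable Hermitian metric $g(0)$. Its volume measure $m=dV_0$ is
  the $2n$-dimensional Hausdorff measure of $X$, and $(X,d_0,m)$ is an
  $RCD(-K,2n)$ space. For $0\leq s\leq t\leq T$ and every covector $\xi$,
  \begin{equation}\label{eq:comp}
    C^{-1}g(t)\leq g(s)\leq C\frac{dV_s}{dV_t}\,g(t),\qquad
    |\xi|_t^2\,dV_t\leq C|\xi|_s^2\,dV_s,
  \end{equation}
  with $C=C(n,K,T)$. Finally, $m(\{d_T(p,\cdot)\leq r\})\leq Ce^{Cr}$.
\end{lem}
\begin{proof}
  Let $s>0$. The $n$ eigenvalues of the Hermitian form $g(s)$ with
  respect to $g(t)$ are at least $e^{-2KT}$, and their product is
  $dV_s/dV_t$. So each of them is at most $C\,dV_s/dV_t$, which proves
  \eqref{eq:comp} for $s>0$.

  A $d_0$-ball of radius $r$ lies in a $d_t$-ball of radius $e^{KT}r$,
  so its $g(t)$-volume is at most $Ce^{Cr}$. By monotone convergence,
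  $dV_t/dV_T$ has a limit in $L^1_\loc$. Now \eqref{eq:mono} and
  \eqref{eq:comp} give the convergence of $g(t)$, and \eqref{eq:comp}
  extends to $s=0$. The last estimate follows from $d_0\leq C(1+d_T)$.

  This inequality also shows that the $d_t$-ball of a given radius about
  $p$ stays in a fixed compact set. Hence the identity map realizes the
  pointed measured Gromov--Hausdorff convergence of $(M,d_t,dV_t)$ to
  $(X,d_0,m)$. There is no collapse, since $m\neq0$, and we apply
  Theorem \ref{thmvol}.
\end{proof}

Note that $m$ and the Lebesgue measure have the same null sets. We next
compare the calculus of $X$, recalled in the appendix, with that of the
tensor $g(0)$.

\begin{lem}\label{lemsob}
  Every $f\in W^{1,2}(X)$ belongs to $W^{1,2}_\loc(M)$, and
  $|\nabla f|=|df|_0$ almost everywhere.
\end{lem}
\begin{proof}
  Suppose first that $f$ is Lipschitz on $X$, and fix a constant vector
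  $v$ in a chart. On almost every line $c$ directed by $v$, the function
  $|v|_0$ is locally integrable and
  $d_0(c(s),c(s'))\leq\int_s^{s'}|v|_0$. So $f$ is absolutely continuous
  on $c$, with $|\partial_vf|\leq|v|_0\lip f$ almost everywhere. Letting
  $v$ run through a countable dense set, we obtain
  $f\in W^{1,2}_\loc(M)$ and $|df|_0\leq\lip f$. By \eqref{eq:comp},
  Theorem \ref{thmcalc}(1) and weak lower semicontinuity, every
  $f\in W^{1,2}(X)$ lies in $W^{1,2}_\loc(M)$ and satisfies
  $|df|_0\leq|\nabla f|$.

  If $f\in C_c^\infty(M)$, then $d_t\leq e^{Kt}d_0$ shows that $f$ is
  Lipschitz on $X$, with $\lip f\leq e^{Kt}|df|_t$ for all $t$. Thus
  $|\nabla f|=|df|_0$ in this case.

  For a general $f$, choose $x^1,\dots,x^{2n}\in C_c^\infty(M)$ which
  are coordinates on some open set, and put $f_c=c_0f+\sum c_ix^i$. At
  almost every point of that set, $Q(c)=|\nabla f_c|^2$ and
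  $Q'(c)=|df_c|_0^2$ are quadratic forms on $\mathbb R^{2n+1}$ with
  $0\leq Q'\leq Q$. They coincide and are positive definite on
  $\{c_0=0\}$. By Theorem \ref{thmcalc}(2), $Q$ has a nonzero null
  vector. It is transverse to $\{c_0=0\}$ and is also null for $Q'$.
  Hence $Q=Q'$.
\end{proof}

We may therefore regard tensors on $X$ as measurable tensors on $M$,
with the metric $g(0)$. We extend them complex multilinearly. In
particular $\Gamma(f,h)=\langle df,dh\rangle_0$ and
$\Gamma_t(f,h)=\langle df,dh\rangle_t$ are complex bilinear, and the
gradient of a holomorphic function has type $(0,1)$.

\begin{lem}\label{lemhess}
  Every $f\in C_c^\infty(M)$ is a Lipschitz function in the domain of
  the Laplacian of $X$. On any open set where $f$ is holomorphic, its
  Hessian on $X$ has type $(2,0)$.
\end{lem}
\begin{proof}
  Since $g(t)$ is K\"ahler and $g(t)\geq C^{-1}g(T)$, both $|df|_t$ and
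  $\Delta_tf=\tr_{\omega(t)}dd^cf$ are uniformly bounded. For
  $u\in W^{1,2}(X)$ we have
  \[\int\Gamma_t(f,u)\,dV_t=-\int u\,\Delta_tf\,dV_t.\]
  By \eqref{eq:comp}, $|du|_t\,dV_t\leq C|du|_0\,dm$. We can thus let
  $t\to0$ by dominated convergence, and find that $f$ has the bounded
  Laplacian $\tr_{\omega(0)}dd^cf$ on $X$.

  The integrated Bochner formula gives
  $\int|\Hess_tf|_t^2\,dV_t\leq C$. So for $f,h\in C_c^\infty(M)$ we
  have $\int|d\Gamma_t(f,h)|_t^2\,dV_t\leq C$. By \eqref{eq:comp},
  $\Gamma_t(f,h)$ is bounded in $W^{1,2}(M,g(T))$, and it converges
  weakly in this space to $\Gamma(f,h)$. Consider the identity
  \[2\Hess f(\nabla h,\nabla k)=\Gamma(h,\Gamma(f,k))
    +\Gamma(k,\Gamma(f,h))-\Gamma(f,\Gamma(h,k)),\]
  for $f,h,k\in C_c^\infty(M)$. It holds for each $g(t)$, and it holds
  on $X$ by Theorem \ref{thmcalc}(3). As $g(t)^{-1}$ converges boundedly
  almost everywhere, the right hand side at time $t$ converges weakly
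  in $L^2(dV_T)$ to the right hand side on $X$. Where $f$ and $h$ are
  holomorphic, the left hand side vanishes for $t>0$, hence also on
  $X$. Locally, the gradients of holomorphic functions span $T^{0,1}$.
  The symmetric tensor $\Hess f$ therefore has type $(2,0)$.
\end{proof}

The next lemma says that the set where $g(0)$ blows up has zero
capacity. Let $U$ be an open set which is relatively compact in a
holomorphic chart $(z^1,\dots,z^n)$. Put
\[D_t=\det\big(\Gamma_t(z^j,\bar z^k)\big),\qquad D=D_0.\]
Up to a positive constant, $D_t=dx/dV_t$. So $D>0$ almost everywhere,
and $D_t$ is uniformly bounded from above near $\bar U$.

\begin{lem}\label{lemcut}
  There are Lipschitz functions $\kappa_k:[0,\infty)\to[0,1]$, each
  vanishing near $0$, such that $\chi_k=\kappa_k(D)$ tends to $1$ almost
  everywhere on $U$ and $\int_U|d\chi_k|_0^2\,dm\to0$.
\end{lem}
\begin{proof}
  Choose $\Lambda$ such that $u_t=\Lambda-\log D_t\geq1$ near $\bar U$
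  for all $t$. Fix a smooth cutoff $\eta$, supported in this
  neighbourhood and equal to $1$ near $\bar U$. By \eqref{eq:krf},
  $\Delta_t\log D_t$ is the scalar curvature, so $\Delta_tu_t\leq2nK$.
  Multiplying by $\eta^2/u_t$ and integrating, we get
  \[\int\eta^2|d\log u_t|_t^2\,dV_t
    \leq\int\big(4|d\eta|_t^2+4nK\eta^2\big)\,dV_t\leq C.\]
  By \eqref{eq:comp}, $\int\eta^2|d\log u_t|_s^2\,dV_s\leq C$ whenever
  $t\leq s$. The functions $\log u_t$ converge to $\log u_0$ in
  $L^2(dx)$ near $\bar U$, because $u_t\leq C+\log^+(dm/dx)$. Let first
  $t\to0$, using weak lower semicontinuity, and then $s\to0$, using
  Fatou's lemma. This gives $\int_U|d\log u_0|_0^2\,dm\leq C$. The
  functions $\chi_k=(1-k^{-1}\log u_0)_+$ have the required properties.
\end{proof}

We now turn to positive times. The following maximum principle is
proved by the usual weighted energy method.
\begin{lem}\label{lemmax}
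  Let $v\geq0$ be locally Lipschitz on $M\times(0,T]$, smooth on
  $\{v>0\}$, and such that $\partial_tv\leq\Delta_tv$ on this set.
  Suppose that $v(\cdot,t)\to0$ almost everywhere as $t\to0$, and that
  \[v\leq C\Big(1+\log^+\frac{dm}{dV_t}\Big)\quad\text{almost everywhere.}\]
  Then $v=0$.
\end{lem}
\begin{proof}
  Since $dm/dV_t\geq C^{-1}$, the growth assumption gives
  $v^2\,dV_t\leq C\,dm$. By Lemma \ref{lemL1} there is $\beta>0$ such
  that $\zeta=e^{-\beta d_T(p,\cdot)}$ belongs to $L^2(m)$. So
  $I(t)=\int v^2\zeta^2\,dV_t$ is bounded, and tends to $0$ with $t$ by
  dominated convergence. The functions $\zeta_k=(\zeta-1/k)_+$ have
  compact support and satisfy $|d\zeta_k|_t\leq C\zeta$. Integrating by
  parts, we find for almost every $t$
  \[\frac d{dt}\int v^2\zeta_k^2\,dV_t
    \leq\int v^2\big(2|d\zeta_k|_t^2+2nK\zeta_k^2\big)\,dV_t\leq CI(t).\]
  Integrate from $s$ to $t$, and let $k\to\infty$ and $s\to0$. We get
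  $I(t)\leq C\int_0^tI$, hence $I=0$.
\end{proof}

Let $\tau$ be a section of a tensor product of copies of $T^{1,0}M$ and
of its dual. A Hermitian metric associates with $\tau$ a section
$\tau^*$ of the dual bundle, which we call its adjoint. It has the same
norm as $\tau$, and $\tau^*(\tau)=|\tau|^2$.

\begin{lem}\label{lemtensor}
  Let $\tau$ be a holomorphic tensor on $M$ whose adjoint $\tau^*$ for
  $g(0)$ agrees almost everywhere with a holomorphic tensor. Then for
  every $t>0$, $\tau$ is parallel for $g(t)$, and $\tau^*$ is its
  adjoint for $g(t)$.
\end{lem}
\begin{proof}
  The function $\tau^*(\tau)$ is holomorphic and real, so it is a
  constant $c=|\tau|_0^2=|\tau^*|_0^2$. We may assume $c>0$. In the
  Bochner formula for a holomorphic tensor, the curvature acts through
  $\Ric$ on each index, and these terms cancel against the time
  derivative of the metric. This gives the well-known identity
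  \begin{equation}\label{eq:boch}
    (\partial_t-\Delta_t)|\tau|_t^2=-2|\nabla\tau|_t^2.
  \end{equation}
  As $\nabla^{0,1}\tau=0$, we also have
  $|d|\tau|_t^2|_t^2\leq2|\tau|_t^2|\nabla\tau|_t^2$. Therefore
  $(\partial_t-\Delta_t)\log|\tau|_t^2\leq0$.

  By \eqref{eq:comp}, $|\tau|_t^2\leq C(dm/dV_t)^N$ for some integer
  $N$. Moreover $|\tau|_t^2\to c$ almost everywhere. So Lemma
  \ref{lemmax} applies to $\log^+(|\tau|_t^2/c)$ and gives
  $|\tau|_t^2\leq c$. In the same way $|\tau^*|_t^2\leq c$. Thus
  \[c=\tau^*(\tau)\leq|\tau^*|_t|\tau|_t\leq c.\]
  Equality in the Cauchy--Schwarz inequality shows that $\tau^*$ is the
  adjoint of $\tau$ for $g(t)$ and that $|\tau|_t^2=c$. By
  \eqref{eq:boch}, $\nabla\tau=0$.
\end{proof}

We come back to the two flows, and use $\ph$ to identify both $M_1$ and
$M_2$ with $X$. They are homeomorphic, so they have the same dimension.
By Lemma \ref{lemL1} they induce the same measure $m$. The space
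$W^{1,2}(X)$, the form $\Gamma$ and the Hessian depend only on
$(X,d,m)$.

From now on, tensors are viewed on $M_1$, types refer to $J_1$ unless
otherwise stated, and $g_0=g_1(0)$. Let $w^1,\dots,w^n$ be holomorphic
coordinates on $M_2$. These functions are locally Lipschitz on $X$. By
Lemma \ref{lemsob}, applied to both flows, they belong to
$W^{1,2}_\loc(M_1)$, and the forms $dw^j,d\bar w^j$ have the same Gram
matrix for $g_0$ as they have on $M_2$ for $g_2(0)$. In other words,
\begin{equation}\label{eq:pull}
  \ph\in W^{1,2}_\loc\quad\text{and}\quad
  \ph^*g_2(0)=g_0\quad\text{almost everywhere.}
\end{equation}
Thus $J_2$ is a measurable $g_0$-orthogonal complex structure on
$TM_1$, whose $(1,0)$-forms are spanned by the $dw^j$. For
$v,v'\in T^{1,0}$, write
\[J_2v=Av+Bv,\quad Av\in T^{1,0},\quad Bv\in T^{0,1},\qquad
  \sigma(v,v')=g_0(Bv,v').\]
Since $J_2$ is skew-symmetric, $A^*=-A$ and $\sigma$ is a $(2,0)$-form.
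Its adjoint $\sigma^*$ is a bivector. These tensors are bounded for
$g_0$.

\begin{lem}\label{lemhol}
  $A$, $\sigma$ and $\sigma^*$ agree almost everywhere with holomorphic
  tensors on $(M_1,J_1)$.
\end{lem}
\begin{proof}
  We work on an open set $U$ which is relatively compact both in a
  holomorphic chart $(z^j)$ of $M_1$ and in a holomorphic chart $(w^j)$
  of $M_2$. After cutting them off away from $\bar U$, we may apply
  Lemma \ref{lemhess} and Theorem \ref{thmcalc}(3) to these coordinates.
  Let $(e^i)$ denote the list $(z^j,\bar z^j)$, and $(f^i)$ the list
  $(w^j,\bar w^j)$.

  \emph{Step 1: a connection.} Let $\mathcal A$ be the algebra of
  restrictions to $U$ of bounded complex functions in $W^{1,2}(X)$. It
  contains $\Gamma(e^i,e^j)$, $\Gamma(e^i,f^j)$ and $\Gamma(f^i,f^j)$.
  It therefore contains the determinants $D^{(1)}$ and $D^{(2)}$ of
  Lemma \ref{lemcut} for the two charts. Put $P=D^{(1)}D^{(2)}$, which
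  is positive almost everywhere, and
  \[\mathcal R=\{P^{-N}u\ :\ u\in\mathcal A,\ N\in\mathbb N\}.\]
  The quotient rule extends $d$ from $\mathcal A$ to a derivation of
  $\mathcal R$, with values in measurable $1$-forms.

  The Gram matrices of $(de^i)$ and $(df^i)$ have determinants
  $\pm(D^{(1)})^2$ and $\pm(D^{(2)})^2$, so they are invertible over
  $\mathcal R$. It follows that $(de^i)$ and $(df^i)$ are two bases of
  the same $\mathcal R$-module of $1$-forms. On this module, define
  \[\nabla\Big(\sum a_i\,de^i\Big)
    =\sum\big(da_i\otimes de^i+a_i\Hess e^i\big).\]
  By the product rule of Theorem \ref{thmcalc}(3), $\nabla$ is
  compatible with $g_0$. In particular, for every vector $V$,
  \[\langle\nabla_Vdf^i,de^j\rangle_0
    =d\Gamma(f^i,e^j)(V)-\Hess e^j(\nabla f^i,V)
    =\Hess f^i(\nabla e^j,V).\]
  Hence $\nabla df^i=\Hess f^i$: both charts define the same connection.
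  We extend it by duality and the Leibniz rule to all tensors with
  components in $\mathcal R$.

  \emph{Step 2: the equations almost everywhere.} By Lemma
  \ref{lemhess}, $\nabla_Vdz^j$ has type $(1,0)$ for $J_1$, and
  $\nabla_Vdw^j$ has type $(1,0)$ for $J_2$. So $\nabla J_1=\nabla
  J_2=0$. The tensors $A$, $\sigma$ and $\sigma^*$ are obtained from
  $g_0$, $g_0^{-1}$, $J_1$ and $J_2$ by sums, products and contractions.
  They therefore have components in $\mathcal R$, and are parallel.

  If $V$ has type $(0,1)$, Lemma \ref{lemhess} gives $\nabla_Vdz^j=0$.
  Since $\nabla$ preserves types, also
  $\nabla_V(\partial/\partial z^j)=0$. Consequently every component $h$
  of $A$, $\sigma$ or $\sigma^*$ in the chart $(z^j)$ satisfies
  $\bar\partial h=0$ almost everywhere. Here $\bar\partial h$ is the
  $(0,1)$-part of the differential of $h$ in $\mathcal R$.

  \emph{Step 3: the equations in the sense of distributions.} Let
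  $\chi_k$ be the product of the cutoffs given by Lemma \ref{lemcut} for
  the two charts. Then $\chi_k\to1$ almost everywhere and
  $\int_U|d\chi_k|_0^2\,dm\to0$. For every $N$, $P^{-N}\chi_k$ is the
  product of bounded Lipschitz functions of $D^{(1)}$ and of $D^{(2)}$.
  So $\chi_kh\in\mathcal A\subset W^{1,2}_\loc(U)$, and
  \begin{equation}\label{eq:dbar}
    \bar\partial(\chi_kh)=h\,\bar\partial\chi_k
  \end{equation}
  holds in the sense of distributions on $U\subset M_1$.

  Let $\lambda_1\geq\dots\geq\lambda_n\geq C^{-1}$ be the eigenvalues of
  $g_0$ with respect to the Euclidean metric of the chart, so that
  $dm=\lambda_1\cdots\lambda_n\,dx$. For the Euclidean norms we have
  \[|A|\leq C\lambda_1^{1/2},\quad
    |\sigma|\leq C(\lambda_1\lambda_2)^{1/2},\quad|\sigma^*|\leq C,\quad
    |d\chi_k|\leq\lambda_1^{1/2}|d\chi_k|_0.\]
  The second bound uses the antisymmetry of $\sigma$; if $n=1$, then
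  $\sigma=0$. In all three cases,
  \[|h|\,dx\leq C\,dm\qquad\text{and}\qquad
    |h|\,|d\chi_k|\,dx\leq C|d\chi_k|_0\,dm.\]
  Thus $\chi_kh\to h$ and $h\,\bar\partial\chi_k\to0$ in $L^1(U,dx)$.
  By \eqref{eq:dbar}, $\bar\partial h=0$ as a distribution, and $h$
  agrees almost everywhere with a holomorphic function.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{uniqcomplex})]
  By Lemmas \ref{lemhol} and \ref{lemtensor}, $A$ and $\sigma$ are
  smooth and parallel for each $g_1(t)$, and $A$ is skew-Hermitian for
  each $g_1(t)$. Define a smooth parallel tensor
  $B_t:T^{1,0}\to T^{0,1}$ by
  \begin{equation}\label{eq:B}
    g_1(t)(B_tv,v')=\sigma(v,v')\quad\text{for all }v,v'\in T^{1,0}.
  \end{equation}
  We claim that $B_t$ does not depend on $t$. The kernel of $\sigma$ is
  parallel, so $g_1(t)$ splits locally as a product of two K\"ahler
  metrics, the first factor being tangent to this kernel. The second
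  factor carries a parallel holomorphic symplectic form, hence is
  Ricci-flat. By \eqref{eq:B}, $B_tv$ is tangent to the second factor,
  so $\Ric(B_tv,\cdot)=0$. Differentiating \eqref{eq:B} in $t$ now gives
  $\partial_tB_t=0$. Letting $t\to0$, we find that $B_t=B$ almost
  everywhere.

  The real tensor $J_2$ is determined by $A$ and $B$. It therefore
  agrees almost everywhere with a smooth tensor on $M_1$, still denoted
  by $J_2$, which is parallel and skew-symmetric for each $g_1(t)$ and
  whose square is $-1$. So $J_2$ is integrable and $g_1(t)$ is K\"ahler
  for it.

  The coordinates $w^j$ of $M_2$ are continuous, lie in
  $W^{1,2}_\loc(M_1)$, and have differentials of type $(1,0)$ for $J_2$.
  They are thus holomorphic on $(M_1,J_2)$. This means that
  $\ph:(M_1,J_2)\to(M_2,J_2)$ is holomorphic. Being bijective, it is a
  biholomorphism. The assertion about the limits follows from
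  \eqref{eq:pull} and Lemma \ref{lemL1}.
\end{proof}

\section{End of the proof}\label{sec:end}

By Proposition \ref{uniqcomplex}, we can assume that $g_1(t)$ and
$g_2(t)$ are K\"ahler--Ricci flows on the same complex manifold $M$,
with the same limit in $L^1_\loc$ as $t\to0$. We denote their K\"ahler
forms and volume measures by $\omega_a(t)$ and $dV_{a,t}$. It remains to
prove that they coincide. For compact $M$ this kind of statement is
known \cite{GZ17,DL17}. The Ricci bound allows a short proof, which
also covers the complete case.

\begin{lem}\label{lempot}
  There is a smooth function $u$ on $M\times(0,T]$ such that
  \[\omega_1(t)-\omega_2(t)=dd^cu,\qquad
    \partial_tu=\log\frac{dV_{1,t}}{dV_{2,t}}.\]
  It tends to $0$ almost everywhere as $t\to0$, and satisfies
  \[-Ct\Big(1+\log^+\frac{dm}{dV_{1,t}}\Big)\leq u\leq
    Ct\Big(1+\log^+\frac{dm}{dV_{2,t}}\Big)
    \quad\text{almost everywhere.}\]
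\end{lem}
\begin{proof}
  Put $\ell_a(t)=\log(dm/dV_{a,t})$, a locally integrable function. By
  \eqref{eq:mono}, $-C\leq\ell_a(s)\leq\ell_a(t)+C$ for $0<s\leq t$. So
  \[u(\cdot,t)=\int_0^t\big(\ell_2(s)-\ell_1(s)\big)\,ds\]
  is defined almost everywhere and satisfies the stated bounds. It
  tends to $0$ almost everywhere and in $L^1_\loc$. By \eqref{eq:krf},
  \[\big(\omega_1(t)-\omega_2(t)\big)-\big(\omega_1(s)-\omega_2(s)\big)
    =dd^c\big(u(\cdot,t)-u(\cdot,s)\big).\]
  Letting $s\to0$ gives $\omega_1(t)-\omega_2(t)=dd^cu(\cdot,t)$ in the
  sense of currents. By elliptic regularity $u(\cdot,T)$ has a smooth
  representative. Since $\ell_2-\ell_1=\log(dV_{1,t}/dV_{2,t})$ is
  smooth for $t>0$, so is $u$.
\end{proof}

\begin{prop}
  $g_1(t)=g_2(t)$ for all $t\in(0,T]$.
\end{prop}
\begin{proof}
  Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $\omega_1(t)$ with
  respect to $\omega_2(t)$. Then
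  \[\partial_tu=\sum\log\mu_j\leq\sum(\mu_j-1)
    =\tr_{\omega_2(t)}dd^cu=\Delta_{g_2(t)}u.\]
  By Lemma \ref{lempot}, we can apply Lemma \ref{lemmax} to
  $\max(u,0)$ and the flow $g_2$. This gives $u\leq0$. Exchanging the
  two flows gives $u\geq0$. Hence $u=0$ and $\omega_1(t)=\omega_2(t)$.
\end{proof}
This completes the proof of Theorem \ref{uniqthm}.

\appendix
\section{Facts from metric geometry and pluripotential theory}

We begin with the distance estimate of Hamilton and Perelman, in the
form given in \cite[Lemma 3.1]{ST21}.
\begin{thm}\label{thmdist}
  Let $(M,g(t))_{t\in(0,T]}$ be a complete Ricci flow with $\Ric\geq-K$
  and $|\Rm|\leq\alpha/t$. Then $d_t$ converges locally uniformly to a
  distance $d_0$ as $t\to0$, and
  \[d_0-\beta\sqrt{\alpha t}\leq d_t\leq e^{Kt}d_0,\]
  where $\beta$ depends only on the dimension.
\end{thm}

The next statement combines the volume convergence theorem of Colding
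and Cheeger--Colding \cite{CC97} with the stability of the $RCD$
condition; see \cite[Theorem 1.2]{DG18}. Hausdorff measures are
normalized to agree with the Lebesgue measure on Euclidean space.
\begin{thm}\label{thmvol}
  Suppose that complete pointed Riemannian $N$-manifolds with
  $\Ric\geq-K$, equipped with their volume measures, converge in the
  pointed measured Gromov--Hausdorff sense to $(X,d,m,p)$ with $m\neq0$.
  Then $m$ is the $N$-dimensional Hausdorff measure of $X$, and
  $(X,d,m)$ is an $RCD(-K,N)$ space.
\end{thm}

On such a space, each $f$ in the Sobolev space $W^{1,2}(X)$ has a
minimal weak gradient $|\nabla f|$, and $|\nabla f|^2=\Gamma(f,f)$ for a
symmetric bilinear form $\Gamma$ with values in $L^1(m)$. Bounded
Sobolev functions form an algebra, and the Leibniz and chain rules
hold. The Laplacian is the generator of the form $\int\Gamma\,dm$. For a
Lipschitz function we put
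\[\lip f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}.\]
The three parts of the following theorem are taken from \cite{AGS14},
\cite{Han18} and \cite[Section 3.3]{Gig18} respectively.
\begin{thm}\label{thmcalc}
  Let $(X,d,m)$ be an $RCD(-K,N)$ space.
  \begin{enumerate}
  \item Lipschitz functions of compact support belong to $W^{1,2}(X)$
    and satisfy $|\nabla f|\leq\lip f$. Every $f\in W^{1,2}(X)$ is the
    $L^2$ limit of Lipschitz functions $f_k$ such that
    $\lip f_k\to|\nabla f|$ in $L^2$.
  \item For any $f_1,\dots,f_k\in W^{1,2}(X)$, the matrix
    $(\Gamma(f_i,f_j))$ has rank at most $N$ almost everywhere.
  \item Every function in the domain of the Laplacian has a Hessian,
    which is a symmetric $2$-tensor in $L^2$. If $f$ and $h$ are
    Lipschitz and belong to this domain, then
    $\Gamma(f,h)\in W^{1,2}(X)$ and
    \[d\,\Gamma(f,h)=\Hess f(\nabla h,\cdot)+\Hess h(\nabla f,\cdot).\]
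  \end{enumerate}
\end{thm}
\begin{rem}
  It is known that the complex structures of K\"ahler manifolds give
  rise to a weakly parallel tensor on a Ricci limit space; see
  \cite{FHS17}. Lemma \ref{lemhess} is the form of this fact that we
  need. The point of Lemma \ref{lemhol} is that a tensor coming from one
  approximation is smooth on the other.
\end{rem}

The last two results are only used in Proposition \ref{propdiam}. The
first is a standard consequence of the heat kernel bounds of
\cite{LY86}.
\begin{thm}\label{thmosc}
  On a closed $N$-manifold with $\Ric\geq-K$ and diameter at most $L$,
  every smooth function satisfies
  $\max u-\min u\leq C(N,K,L)\max|\Delta u|$.
\end{thm}

Part (1) below is Berndtsson's openness theorem \cite{Ber15}, and part
(2) is due to Ko\l odziej \cite{Kol08}.
\begin{thm}\label{thmpsh}
  Let $(M,\theta)$ be a compact K\"ahler manifold of complex dimension
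  $n$.
  \begin{enumerate}
  \item If $\psi$ is quasi-plurisubharmonic and $e^{-\psi}\in L^1$, then
    $e^{-\psi}\in L^q$ for some $q>1$.
  \item For all $q>1$ and $L>0$ there are $\gamma\in(0,1)$ and $C$ with
    the following property. If $\omega=\theta+dd^cu$ is a K\"ahler form,
    $\max u=0$ and $\|\omega^n/\theta^n\|_{L^q}\leq L$, then
    $\|u\|_{C^\gamma}\leq C$.
  \end{enumerate}
\end{thm}

\end{document}
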